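\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide,enumerate}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\HP}{\mathbb{H}{\rm P}}
\newcommand{\CP}{\mathbb{C}{\rm P}}
\newcommand{\RP}{\mathbb{R}{\rm P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title{Self maps of $\HP^n$ and the Feder--Gitler conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the degrees of the self maps of $\HP^n$ for every $n$. As Feder and Gitler conjectured, they are exactly the integers allowed by $K$-theory. For finite $n$ this was known when $n\leq 5$.
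\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be the standard generator of $H^4(\HP^n;\Z)$. A self map of $\HP^n$ multiplies $u$ by an integer, its \emph{degree}, and $\mathbf R_n$ denotes the set of integers that arise in this way. Using Adams operations, Feder and Gitler \cite{FG} proved that $\mathbf R_n$ is contained in the set $\mathbf{FG}_n$ of common solutions $k$ of the congruences
\[
C_m:\qquad \prod_{i=0}^{m-1}(k-i^2)\equiv 0 \bmod
\begin{cases}(2m)! & \text{for $m$ even,}\\ (2m)!/2 & \text{for $m$ odd,}\end{cases}
\qquad 1\leq m\leq n.
\]
They conjectured that the two sets coincide.

The conjecture was settled for $n=2$ by Arkowitz and Curjel \cite{AC}, for $n=3$ by McGibbon \cite{MG2}, and for $n=4,5$ by Granja \cite{Gr}. The case $n=\infty$ follows from Sullivan's construction of unstable Adams operations \cite{Su}, and a stable analogue is proved in \cite{MG1}. For general $n$, the problem at a prime $p$ is to realize all multiples of a certain power of $p$, whose exponent grows logarithmically with $n$. Granja realized all multiples of a power whose exponent grows linearly. We close this gap.

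\begin{thm}\label{main}
$\mathbf R_n=\mathbf{FG}_n$ for every $n\geq 1$.
\end{thm}

By Stasheff's description of $A_n$-maps in terms of projective spaces \cite{St}, this can be restated as follows.

\begin{cor}
The $k$-th power map of $S^3$ admits an $A_n$ structure if and only if $k\in\mathbf{FG}_n$.
\end{cor}

The obstructions to extending a map lie in the homotopy groups of $S^3$. Instead of detecting them, we arrange for them to vanish. At an odd prime we show that precomposition with the Adams operation $\psi^p$ multiplies by $p$ the range in which a map is defined. To see this, view $\HP^{m-1}$ as the sphere bundle of $m$ copies of the Hopf bundle and apply $\psi^p$ to one copy at a time. By Selick's exponent theorem \cite{Se}, each copy kills the obstructions on $p-1$ further cells. This is exactly the rate of growth that the congruences predict. (Playing divisibility against an exponent is a familiar device; see for instance \cite{GT}.)

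At the prime $2$ there is no self map $\psi^2$ of $\HP^\infty$. We iterate the squaring map on the quotient of $\CP^\infty$ by conjugation instead, and keep track of Adams filtration as in \cite{Gr}. We then pass to the normalizer of a maximal torus of $S^3$, and from there to $S^3$ by means of the decomposition of $BS^3$ in \cite{DMW} and a transfer.

Section \ref{local} reduces Theorem \ref{main} to a local statement. Section \ref{extension} proves the basic extension lemma and disposes of the odd primes. Section \ref{tower} recalls the Adams tower of $\HP^\infty$ at $2$ and applies it to the quotient of $\CP^\infty$. The $2$-local maps are constructed in Section \ref{maps}.

\section{The local form of the conjecture}\label{local}

Fix a prime $p$, let $v$ be the $p$-adic valuation, and put $B=\HP^\infty_{(p)}$. By cellular approximation and the arithmetic square, an integer lies in $\mathbf R_n$ as soon as it is the degree of a map $\HP^n\to B$ for every $p$.

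Let $\mathbf D_p$ consist of the integers which are $p$-adic squares if $p$ is odd, and of $0$ and the integers congruent to $1$ mod $8$ if $p=2$. By a theorem of Rector (\cite{Re}, see \cite[Proposition 2.2]{Gr}), every element of $\mathbf D_p$ is the degree of a self map of $B$. For $p$ odd define
\[
m_{2a}=\tfrac{p+1}{2}\,p^a,\qquad m_{2a+1}=p^{a+1}\qquad(a\geq0),
\]
so that $m_{e+2}=pm_e$. The next statement is one half of \cite[Proposition 2.1]{Gr}; we include the short verification.

\begin{prop}\label{arith}
Let $n\geq2$ and $k\in\mathbf{FG}_n\setminus\mathbf D_p$. If $p$ is odd then $n<m_{v(k)}$. If $p=2$ then $2^{2a+1}\mid k$ and $n<2^{a+1}$ for some $a\geq0$.
\end{prop}

\begin{proof}
Let $p$ be odd, $e=v(k)$, $a=\lfloor e/2\rfloor$ and $m=m_e$. As $k$ is not a square, $v(k-i^2)=\min(e,2v(i))$ for all $i$. Put $A=\sum_{j=1}^a 2m/p^j$. The product in $C_m$ has valuation $A$ for $e$ even and $A+1$ for $e$ odd, while $(2m)!$ has valuation $A+1$ and $A+2$ respectively. So $C_m$ fails.

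Let $p=2$. Then $C_2$ forces $k$ to be even, so $v(k)\in\{2a+1,2a+2\}$ for some $a\geq0$. For $m=2^{a+1}$ the product in $C_m$ has valuation $v(k)+2(m-a-2)\leq 2m-2$, while $v((2m)!)=2m-1$. So $C_m$ fails.
\end{proof}

The case $n=1$ being trivial, Theorem \ref{main} now follows from the next result.

\begin{thm}\label{main2}
\begin{enumerate}[(a)]
\item For $p$ odd and $e\geq0$, every multiple of $p^e$ is the degree of a map $\HP^{m_e-1}\to B$.
\item For $p=2$ and $a\geq0$, every multiple of $2^{2a+1}$ is the degree of a map $\HP^{2^{a+1}-1}\to B$.
\end{enumerate}
\end{thm}

\section{An extension lemma and the odd primes}\label{extension}

Put $\varepsilon=p$ if $p$ is odd and $\varepsilon=4$ if $p=2$. We use the $H$-space form of the exponent theorems for $S^3$.

\begin{thm}[Selick \cite{Se}, Cohen \cite{Co}]\label{exponent}
The $\varepsilon$-th power map of $\Omega^2S^3\langle3\rangle_{(p)}$ is null homotopic.
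\end{thm}

For $p$ odd we also need the first homotopy groups of $S^3$ \cite[Chapter XIII]{To}:
\begin{equation}\label{toda}
\text{for } 4\leq i\leq 6p-6,\qquad \pi_i(S^3)_{(p)}=\begin{cases}\Z/p& \text{if } i=2p,\ 4p-3,\ 4p-2,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

A map $b\colon K\to B$ determines a pointed fibration over $K$ with fibres $\Omega_{b(x)}B\simeq S^3_{(p)}$. Since $B$ is simply connected, it is classified by a map $\ad(b)\colon K\to B\to\mathcal B$, where $\mathcal B$ is the universal cover of the classifying space for such fibrations. We have $\pi_i\mathcal B=\pi_{i+2}(S^3)_{(p)}$ for $i\geq2$.

We write $S(\xi)$, $D(\xi)$ and $S^\xi$ for the sphere bundle, disk bundle and fibrewise one-point compactification of a vector bundle $\xi$. A fibrewise map $S(\xi)\to S(\xi')$ suspends to a map $S^\xi\to S^{\xi'}$ and so has a class in the group of fibrewise stable maps.

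\begin{lemma}\label{extend}
Let $K$ be a finite complex of dimension at least $2$, and let $\xi,\xi'$ be vector bundles over $K$ of the same rank, which is at least $\dim K+4$. Let $\gamma\colon S(\xi)\to S(\xi')$ be a fibrewise map whose stable class is $p$-locally divisible by $\varepsilon$. Let $h\colon S(\xi')\to B$ be a map such that $\ad(hs)$ is null for a section $s$ of $S(\xi')$. Then $h\gamma$ extends over $D(\xi)$.
\end{lemma}

\begin{proof}
Write $\xi=\R^4\oplus\zeta$, so that $S(\xi)=S^3\wedge S^\zeta$ fibrewise. The image under $\gamma$ of the base section is a section of $S(\xi')$. All sections are homotopic, so we may take this one to be $s$. Put $b=hs$.

By the Freudenthal theorem, the group of fibrewise pointed homotopy classes $S(\xi)\to S(\xi')$ is the stable group. Hence $\lambda\gamma=\varepsilon\beta$ for some $\beta$ and some integer $\lambda$ prime to $p$. Composition with $h$ is a homomorphism from this group to the group $\Pi$ of fibrewise pointed classes $S(\xi)\to(K\times B,b)$.

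Since $\ad(b)$ is null, adjunction gives $\Pi=[\Sigma^2K^\zeta,S^3_{(p)}]$. The Thom space $K^\zeta$ is simply connected, so $\Pi$ is a quotient of $[K^\zeta,\Omega^2S^3\langle3\rangle_{(p)}]$ and is killed by $\varepsilon$. Therefore $h\gamma=0$ in $\Pi$. This means that $h\gamma$ factors up to homotopy through the projection to $K$.
\end{proof}

Let $G=S^3$, let $T$ be its maximal torus and $N$ the normalizer of $T$. Let $L$ be the standard character of $T$ and $H_l=\Ind_T^NL^l$. Thus $H=H_1$ is the restriction to $N$ of the quaternions. The $T$-map $\varphi\colon L\to L^p$, $z\mapsto z^p/|z|^{p-1}$, induces an $N$-map $\Phi\colon H\to H_p$ of degree $p^2$. We use the same letters for the maps obtained by applying $\varphi$ or $\Phi$ to some summands of a direct sum. Put
\[
X_m=S(mH)/N\simeq S(mH)_{hN}.
\]
This manifold has dimension $4m-2$, and the projection $\pi\colon X_m\to\HP^{m-1}$ is a bundle with fibre $\RP^2$. Degrees of maps $X_m\to B$ are measured against $\pi^*u$. Finally set
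\[
(c,\ell)=(1,p-1)\ \text{ for $p$ odd},\qquad (c,\ell)=(4,4)\ \text{ for } p=2.
\]

\begin{lemma}\label{divisible}
Over $X_\ell$, the stable class of $\Phi^{\wedge c}\colon S^{cH}\to S^{cH_p}$ is $p$-locally divisible by $\varepsilon$.
\end{lemma}

\begin{proof}
We work $p$-locally and write $\Sph$ for the sphere spectrum.

Let $p$ be odd. The class lies in $\pi^0(W)$, where $W$ is the Thom spectrum of $H-H_p$ over $X_{p-1}$. This spectrum has one cell in each of the dimensions $0,4,\dots,4p-8$. The only nonzero positive stem in this range is $\pi_{2p-3}\Sph=\Z/p$. So the degree on the bottom cell is injective on $\pi^0(W)$ and takes the value $p$. As $\Phi$ has degree $p^2$, it is divisible by $p$.

For $p=2$ there are three steps.

\emph{Step 1: over $\CP^3=S(4L)/T$, the class of $\varphi^{\wedge4}$ is divisible by $8$.} It lies in $\pi^0(W)$, where now $W$ is the Thom spectrum of $4L-4L^2$ over $\CP^3$, with cells in dimensions $0,2,4,6$. The Stiefel--Whitney classes of this virtual bundle vanish. Hence the $4$-cell is attached to the $2$-cell by $\eta$, and $\Sq^4$ kills the Thom class. Since $\pi_4\Sph=\pi_5\Sph=0$, the group $\pi^1(W/S^0)$ is $\pi_3\Sph/\eta^3=\Z/4$, generated by $\nu$ on the $4$-cell. The attaching map $W/S^0\to S^1$ is an even element of this group. So there is a class $\omega\in\pi^0(W)$ of degree $2$.

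The classes $\varphi^{\wedge4}$ and $8\omega$ have degree $16$. Both have Adams filtration at least $3$, because $\varphi^{\wedge 4}$ factors through four maps of Thom spectra which multiply the Thom class by $2$. The $E_2$ term of the stable Adams spectral sequence of $\Sph$ vanishes in filtration $\geq3$ in the stems $2$, $4$ and $6$. Hence the degree is injective on classes of filtration $\geq3$ in $\pi^0(W)$, and $\varphi^{\wedge4}=8\omega$.

\emph{Step 2: there is a map $\Sph/8\wedge\Sph/8\to\Sph/4$ under $\Sph$ which is Borel equivariant for the transposition on the source and the trivial action on the target.} The fibre of $\Sph\to\Sph/8\wedge\Sph/8$ is the homotopy pushout $M$ of
\[
\Sigma_{2+}\wedge\Sph\xleftarrow{\ 8\ }\Sigma_{2+}\wedge\Sph\longrightarrow\Sph .
\]
In the Mayer--Vietoris sequence for $[M,\Sph]$, the restriction $\pi^{-1}(B\Sigma_{2+})\to\pi_1\Sph$ is onto. Hence $[M,\Sph]$ is the group of pairs $(y,z)\in\pi_0\Sph\oplus\pi^0(B\Sigma_{2+})$ with $8y=\deg z$. The fibre inclusion $M\to\Sph$ is the pair $(8,\,8\wedge8)$. In the Burnside ring $8\wedge8=8+28[\Sigma_2]$, so this pair is $4\cdot(2,\,2+7[\Sigma_2])$. Thus $M\to\Sph\to\Sph/4$ is null, as required.

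\emph{Step 3.} Let $\Nm$ be the functor from spectra over $BT$ to spectra over $BN$ which smashes together the fibres over the two sheets of $BT\to BN$. Then $\Nm(\varphi)=\Phi$. By Step 1 and the cofibre sequence $S(4L)_+\to S^0\to S^{4L}$, the mod $8$ reduction of $\varphi^{\wedge4}$ factors over $BT$ as
\[
S^{4L}\wedge S^0\to S^{4L}\wedge S^{4L}\to S^{4L^2}\wedge\Sph/8.
\]
Apply $\Nm$ and compose with the map of Step 2. This factors the mod $4$ reduction of $\Phi^{\wedge4}$ through $S^{4H}\wedge S^0\to S^{4H}\wedge S^{4H}$, which is null over $S(4H)_{hN}=X_4$.
\end{proof}

\begin{prop}\label{multiply}
Let $\sigma\colon S(mH_p)_{hN}\to B$ be a map and put $\sigma_0=\sigma\Phi\colon X_m\to B$. Then $\sigma_0$ extends over $X_{pm}$ in each of the following cases.
\begin{enumerate}[(a)]
\item $p$ is odd, $m\geq p$ or $m=(p+1)/2$, and $p$ divides the degree of $\sigma_0$.
\item $p=2$, $m\geq8$ is divisible by $4$, and $\ad(\sigma_0)$ is null on $X_4$.
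\end{enumerate}
\end{prop}

\begin{proof}
For $0\leq i\leq m/c$ put $W_i=i(c+\ell)H\oplus(m-ic)H_p$. Then $W_0=mH_p$ and $W_{m/c}=pmH$. We construct maps $h_i\colon S(W_i)_{hN}\to B$ which pull back to $\sigma_0$ on $X_m$, starting with $h_0=\sigma$.

Write $W_i=R\oplus cH_p$, so that $W_{i+1}=R\oplus cH\oplus\ell H$. Let $\xi$ and $\xi'$ be the bundles over $K=X_\ell$ associated with $R\oplus cH$ and $R\oplus cH_p$. The space $S(W_{i+1})_{hN}$ is obtained from $S(R\oplus cH)_{hN}$ by attaching $D(\xi)$. Define $h_{i+1}$ on $S(R\oplus cH)_{hN}$ to be $h_i\Phi$. We must extend the composite
\[
S(\xi)\xrightarrow{\ \Phi\ }S(\xi')\longrightarrow S(W_i)_{hN}\xrightarrow{\ h_i\ }B
\]
over $D(\xi)$. We check the hypotheses of Lemma \ref{extend}. Divisibility is Lemma \ref{divisible}.

In case (b), the maps $S(4H)\subset S(mH)\to S(W_i)$ define a section of $S(\xi')$ on which $h_i$ is $\sigma_0|X_4$. In case (a), the restriction $b$ of $h_i$ to any section has degree divisible by $p$, so it is zero in reduced mod $p$ cohomology. By \eqref{toda}, the only obstruction to $\ad(b)$ being null lies in $H^{2p-2}(K;\F_p)$. It is pulled back from $B$, and so vanishes.

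The bundles have rank $4(m+i\ell)$ and $\dim K=4\ell-2$. So the rank condition holds unless $m=(p+1)/2$ and $i=0$. In that case the rank is $2p+2$, and we apply Lemma \ref{extend} over the $(2p-2)$-skeleton of $K$. The obstruction over a $d$-cell of $K$, where $2p-1\leq d\leq 4p-6$, then lies in $\pi_{d+2p}(S^3)_{(p)}$, which is zero by \eqref{toda}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(a)]
By \eqref{toda}, the map $B\to K(\Z_{(p)},4)$ is $(2p+1)$-connected, which gives the case $e=0$. The only obstruction to lifting $ku\colon\HP^{p-1}\to K(\Z_{(p)},4)$ to $B$ is pulled back from $H^{2p+2}(K(\Z_{(p)},4);\F_p)$. It vanishes when $p\mid k$, which gives the case $e=1$.

Now let $f\colon\HP^{m-1}\to B$ have degree $k$, where $m=m_e$. As $p$ is odd, the $p$-th power map of $T$ extends to an endomorphism of $N$, along which $H$ pulls back to $H_p$. We obtain a map
\[
\sigma\colon S(mH_p)_{hN}\to X_m\xrightarrow{\ f\pi\ }B
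\]
for which $\sigma_0$ has degree $p^2k$. By Proposition \ref{multiply}, $\sigma_0$ extends over $X_{pm}$. The projection $X_{pm}\to\HP^{pm-1}$ is a $\Z_{(p)}$-homology equivalence, so $p^2k$ is the degree of a map $\HP^{m_{e+2}-1}\to B$. The result follows by induction.
\end{proof}

\section{The Adams tower at the prime $2$}\label{tower}

From now on $p=2$, and cohomology has coefficients in $\F_2$ unless stated otherwise. A map of pairs, or of pointed spaces, is \emph{homologically trivial} if it is zero in relative, or reduced, cohomology.

The Massey--Peterson construction \cite{MP,HM}, applied to a minimal resolution, gives a tower
\[
B\to\cdots\to E_2\to E_1\to E_0=K(\Z/2,4).
\]
Each $E_{s+1}\to E_s$ is a principal fibration whose fibre is a product of spaces $K(\F_2,i)$, and $\pi_4E_s=\Z/2^{s+1}$. Let $B_s$ be the fibre of $B\to E_s$; it is the Adams cover denoted $\overline{\HP^\infty}\{s\}$ in \cite{Gr}. The group $\pi_dB_s$ is computed by a spectral sequence whose $E_2$ term consists of the groups
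\[
\E^{s',d}=\Ext^{s'+1}_{\mathcal U}(\Sigma^3\F_2,\Sigma^{s'+d}\F_2),\qquad s'\geq s,
\]
where $\mathcal U$ is the category of unstable modules. Up to reindexing this is the unstable Adams $E_2$ term of $S^3$. The facts we need about it are read off from \cite[Theorem 3.2 and Figure 1]{Gr}, which assembles results of Adams \cite{Ad} and Mahowald \cite{Ma1,Ma2} and low dimensional tables \cite{CM,Ta}.

\begin{thm}[Adams, Mahowald]\label{chart}
Consider the groups $\E^{s,d}$ with $d>4$.
\begin{enumerate}[(a)]
\item Let $i\geq0$ and $s\geq4i$. The groups vanish for $d<8i+5$. For $d=8i+5$ there is a single nonzero class $\mu$, and it has $s=4i$. For $d=8i+6$ the groups vanish when $s>4i+1$. Moreover $h_1\mu\neq0$ and $h_0\E^{4i,8i+6}=0$.
\item The groups vanish for $s\geq3$ and $d=7,8,11,12$.
\item Let $s\geq9$. The groups vanish for $d=27$. For $d=23$ there are two nonzero classes, with $s=9$ and $s=10$. They detect a cyclic subgroup of order $4$ of $\pi_{23}B\cong\pi_{22}(S^3)_{(2)}$ on which the stable real $e$-invariant is injective.
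\end{enumerate}
\end{thm}

It is convenient to remove the bottom homotopy group. Let $P_s$ be the homotopy pullback of
\[
E_s\to K(\Z/2^{s+1},4)\leftarrow K(\Z_{(2)},4).
\]
Then $P_0=K(\Z_{(2)},4)$. The map $P_{s+1}\to P_s$ is again principal, with the same fibre as $E_{s+1}\to E_s$ except that the factor $K(\F_2,4)$ is omitted. The fibre $F_s$ of $B\to P_s$ is the $4$-connected cover of $B_s$. Since $d_1=0$, Theorem \ref{chart}(a) gives:
\begin{equation}\label{edge}
\begin{gathered}
F_{4i}\text{ is $(8i+4)$-connected},\qquad \pi_{8i+5}F_{4i}=\Z/2,\qquad 2\,\pi_{8i+6}F_{4i}=0,\\
\text{and composition with $\eta$ is injective on }\pi_{8i+5}F_{4i}.
\end{gathered}
\end{equation}

A \emph{square of level $s$} on a pair $(X,A)$ is a map $X\to P_s$ together with a lift of its restriction to $A$ to $B$. The obstruction to lifting it to a square of level $s+1$, with the same map $A\to B$, lies in a product of groups $H^*(X,A)$. Hence:

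\begin{lemma}\label{gain}
The pullback of a square of level $s$ along a homologically trivial map of pairs lifts to a square of level $s+1$.\qed
\end{lemma}

Let $V$ be the standard representation of $O(2)$. Let $V_2$ be its pullback along the endomorphism of $O(2)$ which squares rotations and fixes the reflection $\rho=\operatorname{diag}(1,-1)$. Then $\varphi$ is an equivariant map $V\to V_2$. Put $U=S(\infty V)$ and
\[
Z=U/O(2)=\CP^\infty/\text{conjugation},\qquad Z_r=S(rV)/O(2).
\]
The space $Z_r$ has dimension $2r-2$, and $Z_{r+1}$ is obtained from it by attaching a cone on $\Sigma^r\RP^{r-1}$. So $Z_2$ is contractible, $Z_3\simeq S^4$, and $Z$ is $3$-connected. Moreover $H^4(Z;\Z)=H^4(Z_3;\Z)$ is generated by a class $\iota$ which pulls back to $\pm2c_1^2$ on $\CP^\infty$. Applying $\varphi$ to each coordinate defines a self map $\psi$ of $Z$ with $\psi^*\iota=4\iota$.

For a sum $W$ of copies of $V$ and $V_2$, consider the pair
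\[
Z(W)=\big((U\times D(W))/O(2),\ (U\times S(W))/O(2)\big).
\]
The formula $(z,w)\mapsto(w,\sqrt{1-|w|^2}\,z)$ defines a map $Z(rV)\to(Z,Z_r)$. It is an equivalence of pairs, because the fixed set in $U$ of each isotropy group is contractible. With $\varphi(z)$ in place of $z$, the same formula defines a map $Z(rV_2)\to(Z,Z_r)$. Equivariant maps $U\to S(\infty V_2)$ are unique up to homotopy, so the composite
\begin{equation}\label{factor}
(Z,Z_r)\simeq Z(rV)\xrightarrow{\varphi}Z((r-1)V\oplus V_2)\xrightarrow{\varphi}\cdots\xrightarrow{\varphi}Z(rV_2)\to(Z,Z_r)
\end{equation}
is $\psi$ on the total spaces. Let $\Delta\cong(\Z/2)^2$ be the group of diagonal matrices in $O(2)$.

\begin{lemma}\label{Z}
\begin{enumerate}[(a)]
\item The composite $B\Delta\to BO(2)\to Z$ is null homotopic.
\item The maps $BO(2)\to Z$ and $(BO(2),S(rV)_{hO(2)})\to(Z,Z_r)$ are homologically trivial, and so are the $r$ maps labelled $\varphi$ in \eqref{factor}.
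\item Let $4\mid r$. If $\kappa\in H^{2r-2}(Z)$ and $\Sq^2\kappa=0$, then $\kappa$ restricts to zero on $Z_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map factors through $U^\rho/\Delta=\RP^\infty$. This is one end of the join $U/\Delta=\RP^\infty*\RP^\infty$, in which it contracts.

(b) Let $Y$ be the Thom space of $W=iV\oplus jV_2$ over $U/SO(2)=\CP^\infty$, with its involution $\rho$. The quotient space of the pair $Z(W)$ is $Y/\rho$. This is the homotopy pushout of
\[
Y_{h\rho}\leftarrow Y^\rho\wedge B\Z/2_+\to Y^\rho .
\]
The three terms are Thom spaces over $BO(2)$, $B\Delta$ and $\RP^\infty$. Write $H^*(B\Delta)=\F_2[x,y]$, with $x$ and $y$ the two diagonal characters. The complement of the $\rho$-fixed line is the character $y$ in $V$ and $x+y$ in $V_2$. So the Thom isomorphisms identify the restriction map in the Mayer--Vietoris sequence with
\[
\F_2[x,y]^{\Sigma_2}\oplus\F_2[x]\to\F_2[x,y],\qquad (f,g)\mapsto y^i(x+y)^jf+g .
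\]
This map is injective if $W\neq0$, and injective in positive degrees if $W=0$. It follows that $Y_{h\rho}\to Y/\rho$ is zero in cohomology in positive degrees, which proves the first two claims. It also follows that the connecting homomorphism
\[
\delta\colon\tilde H^{*-1}(Y^\rho\wedge B\Z/2_+)\to\tilde H^*(Y/\rho)
\]
is onto in positive degrees. On the fixed line, $\varphi$ is $t\mapsto|t|$, so the map it induces on $Y^\rho$ is null homotopic. The last claim follows from the naturality of $\delta$.

(c) Take $W=0$. The kernel of $\delta\colon\F_2[x,y]\to H^{*+1}(Z)$ is spanned by the symmetric polynomials and the powers of $x$. So $\kappa=\delta f$, where $f$ is a sum of monomials $x^iy^j$ with $i>j$ and $i+j=2r-3$. The fixed set of $\CP^{r-1}$ is $\RP^{r-1}$, so the monomials with $i\geq r$ contribute zero on $Z_r$. It remains to show that $x^{r-1}y^{r-2}$ does not occur in $f$.

Let $\lambda(g)$ be the sum of the coefficients of $x^ry^{r-1}$ and $x^{r-1}y^r$ in $g$. Then $\lambda$ vanishes on $\ker\delta$, so $\lambda(\Sq^2f)=0$. As $4\mid r$, the value $\lambda(\Sq^2(x^iy^j))$ is $\binom{r-2}{2}=1$ for $i=r-1$. It is $\binom{r-3}{2}=0$ for $i=r$, and it is $0$ for $i>r$.
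\end{proof}

\begin{prop}\label{onZ}
Let $k'\in\Z$. For each $j\geq0$, with $r=2^{j+2}$, there is a map $f_j\colon Z\to P_{r-4}$ which pulls the fundamental class back to $4^jk'\iota$ and whose restriction to $Z_r$ has a lift $g_j\colon Z_r\to B$. These maps can be chosen so that $f_{j+1}$ is a lift of $f_j\psi$.
\end{prop}

\begin{proof}
We first show that, when $4\mid r$, every map $f\colon Z\to P_{r-4}$ lifts to $B$ over $Z_r$. Pull $B\to P_{r-4}$ back to a fibration over $Z$. By \eqref{edge} its fibre is $(2r-4)$-connected, and the fundamental class in degree $2r-3$ is killed by $\Sq^2$. This class transgresses to the primary obstruction $\kappa\in H^{2r-2}(Z)$. Since $Z$ is $2$-connected, the transgression into $H^{2r}(Z)$ has no indeterminacy, so $\Sq^2\kappa=0$. By Lemma \ref{Z}(c), $\kappa$ vanishes on $Z_r$. There is no further obstruction because $\dim Z_r=2r-2$.

Now take $f_0=k'\iota$. Given $f_j$ and $g_j$, pull this square of level $r-4$ back along \eqref{factor}. By Lemmas \ref{gain} and \ref{Z}(b) it lifts to level $2r-4$, and this defines $f_{j+1}$.
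\end{proof}

\section{Construction of maps at the prime $2$}\label{maps}

We begin with two lemmas for passing from $N$ to $G$. Let $Q_8\subset N$ be the quaternion group. Its normalizers in $N$ and in $G$ are the generalized quaternion group $Q_{16}$ and the binary octahedral group $O_{48}$. The first lemma is a form of the obstruction theory of \cite{JMO} in rank one.

\begin{lemma}\label{descent}
Let $P$ be a simply connected $2$-local space with finitely many nonzero homotopy groups. If a map $X_n\to P$ becomes null on $S(nH)/Q_8$, then it factors up to homotopy through $\pi\colon X_n\to\HP^{n-1}$.
\end{lemma}

\begin{proof}
Put $Y=S(nH)$. The homotopy pushout of $G/N\leftarrow G/Q_{16}\to G/O_{48}$ is $\Z_{(2)}$-acyclic \cite{DMW}. Hence the homotopy pushout of $Y/N\leftarrow Y/Q_{16}\to Y/O_{48}$ maps to $Y/G$ by a $\Z_{(2)}$-homology equivalence. It therefore suffices to factor the given map on $Y/Q_{16}$ through $Y/O_{48}$.

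The group $O_{48}/Q_8=\Sigma_3$ acts on the null component $M$ of $\Map(Y/Q_8,P)$. The given map on $Y/Q_{16}$ is a homotopy fixed point of $M$ for $Q_{16}/Q_8=\Z/2$, and we must extend it to $\Sigma_3$.

The space $M$ is connected and nilpotent. Refining its Postnikov tower by the lower central series gives a finite equivariant tower with fibres $K(A,i)$, where $i\geq1$ and $A$ is a $\Z_{(2)}[\Sigma_3]$-module. Such a module is the sum of its $\Z/3$-invariants and a module that is induced over $\Z/2$. So $H^i(\Sigma_3;A)\to H^i(\Z/2;A)$ is an isomorphism for all $i\geq1$. At each stage of the tower, injectivity in degree $i+1$ shows that a lift exists over $B\Sigma_3$. Surjectivity in degree $i$ shows that it can be chosen to restrict to the given lift over $B\Z/2$.
\end{proof}

\begin{lemma}\label{transfer}
Let $t\colon\HP^{n-1}\to P$ be a map to any space. If $t\pi$ extends over $X_{2n}$, then $t$ extends over $\HP^{2n-1}$.
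\end{lemma}

\begin{proof}
The space $\HP^{2n-1}$ is obtained from $\HP^{n-1}$ by attaching the disk bundle of $\xi=nH$ over a second copy $K$ of $\HP^{n-1}$. Likewise $X_{2n}$ is obtained from $X_n$ by attaching the disk bundle of $\pi^*\xi$. Choose a section of $S(\xi)$. Then $t$ and the attaching map define a fibrewise pointed map $h\colon S(\xi)\to K\times P$, and we must show that $h$ is fibrewise null.

By hypothesis $h$ becomes null over $X_n$. In other words, its composite with the projection
\[
q\colon S(\xi)\wedge_K(X_n)_+\to S(\xi)
\]
is fibrewise null. The transfer \cite{BG} of the $\RP^2$-bundle $X_n\to K$ gives a fibrewise stable map $\tau$ in the opposite direction, and $q\tau$ has degree $\chi(\RP^2)=1$ on fibres. The fibres of the target of $\tau$ are $(4n-2)$-connected, and $\dim S(\xi)=8n-5$. So $\tau$ desuspends, and $q\tau$ is a fibre homotopy equivalence. Since $hq\tau$ is null, so is $h$.
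\end{proof}

Theorem \ref{main2}(b) is trivial for $a=0$ and known for $a=1$ (see \cite{MG2} or \cite[Theorem 4.3]{Gr}). For the rest of the paper fix $a\geq2$ and put
\[
j=a-1,\qquad r=2^{a+1},\qquad n=r/2,\qquad k=2^{2a+1}k'=8\cdot4^jk'.
\]
We must construct a map $\HP^{2n-1}\to B$ of degree $k$.

Identify $N/\{\pm1\}$ with $O(2)$. Then $Q_8$ maps onto $\Delta$, and $H_2$ is the pullback of $V\oplus V$. Let $\theta$ be the composite $BN\to BO(2)\to Z$, and fix the sign of $\iota$ so that $\theta^*\iota=8u$. With $f_j$ and $g_j$ as in Proposition \ref{onZ}, define
\[
\sigma\colon S(nH_2)_{hN}\to S(rV)_{hO(2)}\to Z_r\xrightarrow{\ g_j\ }B,\qquad\quad \sigma_0=\sigma\Phi\colon X_n\to B.
\]
The map $\sigma_0$ has degree $k$ and is a lift of $f_j\theta|X_n$. We write $\tau_{\leq d}$ for Postnikov sections.

\begin{lemma}\label{half}
There is a map $t\colon\HP^{n-1}\to B$ with $t\pi\simeq\sigma_0$.
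\end{lemma}

\begin{proof}
We have $\dim X_n=2r-2$. So by Lemma \ref{descent} it is enough to show that $\sigma_0$ gives a null map $S(nH)/Q_8\to\tau_{\leq2r-2}B$.

By Lemma \ref{Z}(a), the map $S(rV)_{h\Delta}\to Z_r\to B$ becomes null in $P_{r-4}$, so it lifts to $F_{r-4}$. Put $F=\tau_{\leq2r-2}F_{r-4}$. The map $S(rV)_{h\Delta}\to B\Delta$ is $(2r-1)$-connected, so the lift induces a map $w\colon B\Delta\to F$. It suffices to prove that $w$ is null on $BQ_8$. By \eqref{edge}, $F$ has two nonzero homotopy groups. They are elementary abelian and lie in degrees $2r-3\geq13$ and $2r-2$.

Let $J=S(3x)\times S(3y)$, where $x$ and $y$ now denote the sign representations of $\Delta$. The join $J*J$ is a free $\Delta$-complex of dimension $9$, so $w$ is null on $(J*J)_{h\Delta}$. Thus $w|BQ_8$ is pulled back from a map of pairs along
\[
(BQ_8,\emptyset)\to(BQ_8,J_{hQ_8})\to(BQ_8,(J*J)_{hQ_8}).
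\]
Let $\tilde J$ be the cofibre of $J_+\to S^0$. These two maps are the Borel constructions on $Y\to Y\wedge\tilde J$, for $Y=S^0$ and $Y=\tilde J$. The Euler classes $x^3$ and $y^3$ vanish in $H^*(BQ_8)$. By the Gysin sequence, $Y\wedge J_+\to Y$ is therefore injective in Borel cohomology, and so both maps are homologically trivial. Pulling back along the second kills the class in degree $2r-3$. Pulling back along the first then kills the remaining class in degree $2r-2$.
\end{proof}

\begin{lemma}\label{untwisted}
If $a\geq3$, then $\ad(\sigma_0)$ is null on $X_4$.
\end{lemma}

\begin{proof}
Apply Lemmas \ref{Z}(a) and \ref{descent} with target $\tau_{\leq14}Z_{(2)}$. This gives a map $\theta'\colon\HP^3\to Z_{(2)}$ with $\theta'\pi\simeq\theta|X_4$. It is homologically trivial, because $\theta$ is and $\pi^*$ is injective. The fibre $F_{r-4}$ is $28$-connected. Hence $f_j\theta'$ lifts to a map $t_0\colon\HP^3\to B$ of degree $k$, and $t_0\pi\simeq\sigma_0|X_4$. We show that $\ad(t_0)$ is null.

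As $j\geq2$, the map $f_{j-1}$ lands in $P_s$ with $s\geq4$ and is null in $E_0$. The image of $t_0$ in $E_3$ is that of $f_{j-1}\psi\theta'$. Since $Z_2$ is contractible, \eqref{factor} with $r=2$ shows that $\psi$ is a composite involving two homologically trivial maps, and $\theta'$ is a third. Now a map which is null in $E_s$ becomes null in $E_{s+1}$ after precomposition with a homologically trivial map. So $t_0$ is null in $E_3$ and lifts to $B_3$.

The map $B_3\to B$ is multiplication by $16$ on $\pi_4$. By Theorem \ref{chart}(b), maps $\HP^3\to B_3$ are classified by their degree, and every degree occurs. Let $\omega$ be a self map of $\HP^3_{(2)}$ of degree $8$, which exists by the case $a=1$. As $2^7\mid k$, we conclude that $t_0\simeq t_1\omega$ for a map $t_1\colon\HP^3_{(2)}\to B$ of degree $k/8$.

We have $\pi_4\mathcal B=\Z/4$ and $\pi_8\mathcal B=\pi_{10}(S^3)_{(2)}=0$. So $\ad(t_1)$ is null on $\HP^2$ and factors through $S^{12}$. The map $\omega$ has degree $8^3$ on the top cell, and $4$ kills $\pi_{12}\mathcal B$. Hence $\ad(t_0)=\ad(t_1)\omega$ is null.
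\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(b)]
Let $t$ be the map of Lemma \ref{half}; it has degree $k$.

Suppose $a\geq3$, so that $n\geq8$. By Lemma \ref{untwisted} and Proposition \ref{multiply}(b), the map $\sigma_0\simeq t\pi$ extends over $X_{2n}$. By Lemma \ref{transfer}, $t$ extends over $\HP^{2n-1}$.

Suppose $a=2$, so that $n=4$ and $r=8$. The maps $f_1$ and $g_1$ form a square of level $4$ on $(Z,Z_8)$. Pull it back along
\[
(BN,X_4)\to(BN,S(3H\oplus H_2)_{hN})\to\cdots\to(BN,S(4H_2)_{hN})\to(Z,Z_8).
\]
The last map is homologically trivial by Lemma \ref{Z}(b). So are the other four, since they multiply the Thom class by $4$. By Lemma \ref{gain}, the image of $\sigma_0$ in $P_9$ extends over $BN$. Lemma \ref{transfer} then gives a map $\HP^7\to P_9$ of degree $k$.

The obstructions to lifting this map to $B$ lie in the groups $\pi_{4i-1}F_9$ with $i\leq7$. By Theorem \ref{chart}, these vanish except for $\pi_{23}F_9$, which injects into $\pi_{23}B$ and is detected there by the $e$-invariant. Choose a lift $f\colon\HP^5\to B$. The obstruction in $\pi_{23}F_9$ maps to the obstruction $o(f)\in\pi_{23}B$ to extending $f$ over $\HP^6$. By the $2$-local form of \cite[Proposition 4.2]{Gr}, the stable $e$-invariant of $o(f)$ vanishes if and only if $k$ satisfies $C_1,\dots,C_6$ at the prime $2$. Every multiple of $32$ does so \cite[Proposition 2.1]{Gr}. Hence the lift exists over $\HP^6$, and therefore over $\HP^7$.
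\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{DMW}
\bibitem[Ad]{Ad} J. F. Adams, \emph{On the groups $J(X)$. IV}, Topology 5 (1966), 21--71.
\bibitem[AC]{AC} M. Arkowitz and C. R. Curjel, \emph{On maps of $H$-spaces}, Topology 6 (1967), 137--148.
\bibitem[BG]{BG} J. C. Becker and D. H. Gottlieb, \emph{The transfer map and fiber bundles}, Topology 14 (1975), 1--12.
\bibitem[Co]{Co} F. R. Cohen, \emph{Two-primary analogues of Selick's theorem and the Kahn--Priddy theorem for the $3$-sphere}, Topology 23 (1984), 401--421.
\bibitem[CM]{CM} E. Curtis and M. Mahowald, \emph{The unstable Adams spectral sequence for $S^3$}, Contemp. Math. 96 (1989), 125--162.
\bibitem[DMW]{DMW} W. G. Dwyer, H. R. Miller and C. W. Wilkerson, \emph{The homotopic uniqueness of $BS^3$}, Lecture Notes in Math. 1298 (1987), 90--105.
\bibitem[FG]{FG} S. Feder and S. Gitler, \emph{Mappings of quaternionic projective spaces}, Bol. Soc. Mat. Mex. 18 (1973), 33--37.
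\bibitem[Gr]{Gr} G. Granja, \emph{Self maps of $\HP^n$ via the unstable Adams spectral sequence}, arXiv:math/0305315.
\bibitem[GT]{GT} B. Gray and S. Theriault, \emph{An elementary construction of Anick's fibration}, Geom. Topol. 14 (2010), 243--275.
\bibitem[HM]{HM} J. Harper and H. R. Miller, \emph{Looping Massey--Peterson towers}, London Math. Soc. Lecture Note Ser. 139 (1989), 69--86.
\bibitem[JMO]{JMO} S. Jackowski, J. McClure and B. Oliver, \emph{Homotopy classification of self-maps of $BG$ via $G$-actions. I, II}, Ann. of Math. 135 (1992), 183--270.
\bibitem[Ma1]{Ma1} M. Mahowald, \emph{The order of the image of the $J$-homomorphism}, Bull. Amer. Math. Soc. 76 (1970), 1310--1313.
\bibitem[Ma2]{Ma2} M. Mahowald, \emph{On the double suspension homomorphism}, Trans. Amer. Math. Soc. 214 (1975), 169--178.
\bibitem[MP]{MP} W. Massey and F. Peterson, \emph{The mod $2$ cohomology structure of certain fibre spaces}, Mem. Amer. Math. Soc. 74 (1967).
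\bibitem[MG1]{MG1} C. McGibbon, \emph{Self maps of projective spaces}, Trans. Amer. Math. Soc. 271 (1982), 325--346.
\bibitem[MG2]{MG2} C. McGibbon, \emph{Multiplicative properties of power maps. II}, Trans. Amer. Math. Soc. 274 (1982), 479--508.
\bibitem[Re]{Re} D. Rector, \emph{Loop structures on the homotopy type of $S^3$}, Lecture Notes in Math. 249 (1971), 99--105.
\bibitem[Se]{Se} P. Selick, \emph{Odd primary torsion in $\pi_k(S^3)$}, Topology 17 (1978), 407--412.
\bibitem[St]{St} J. Stasheff, \emph{$H$-spaces from a homotopy point of view}, Lecture Notes in Math. 161 (1970).
\bibitem[Su]{Su} D. Sullivan, \emph{Geometric topology I. Localization, periodicity and Galois symmetry}, MIT notes (1970).
\bibitem[Ta]{Ta} M. Tangora, \emph{Computing the homology of the lambda algebra}, Mem. Amer. Math. Soc. 337 (1985).
\bibitem[To]{To} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Studies 49 (1962).
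\end{thebibliography}

\end{document}
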